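# Linear hashing and uniform dilations below the cube root

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be any set of $n$ integers and let $\alpha$ be uniform in $\mathbb R/\mathbb Z$. We prove that the fullest arc of length $1/n$ contains at most $n^{2/7+o(1)}$ of the points $\alpha x$, $x\in X$, in expectation. The previous exponent, $1/3$, had stood since 2000. We also obtain the first power improvements of Knudsen's bound $O((n\log n)^{1/3})$ on the expected maximum load of the hash function $((ax+b)\bmod p)\bmod n$. They hold for every key set when $p\ge n^{3+\gamma}$ or $p\le n^{5/3-\gamma}$, for any fixed $\gamma>0$, and for every universe size when the prime is chosen at random. The proof treats hash bins as lines and applies an arithmetic slice count in the style of Katz–Tao.

## 1. Introduction

### The problem and previous results

For a set $X$ of $n\ge2$ integers and $\alpha\in\mathbb R/\mathbb Z$, put
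$$\Lambda_X(\alpha)=\max_I\#\{x\in X:\alpha x\in I\},$$
where $I$ runs over closed arcs of length $1/n$. Two problems concern this quantity.

*Uniform dilations.* How small can $\Lambda_X(\alpha)$ be made, for the worst $X$? The underlying question goes back to Komlós and Ruzsa [10, Problem 17(4)]. Konyagin, Ruzsa and Schlag [9], building on Alon and Peres [1], proved the bound $n^{1/3+o(1)}$.

*Linear hashing.* For a prime $p>n$ and independent uniform $a,b\in\mathbb F_p$, the Carter–Wegman hash function [4] is
$$f_{a,b}(x)=((ax+b)\bmod p)\bmod n .$$
Its maximum load on $X$ is the largest number of keys sent to one value. Knudsen [8] proved that the expected maximum load is $O((n\log n)^{1/3})$.

Bakshi, Conway, Komlós, Kuszmaul and Westover [3] relate the two problems and record $O((n\log n)^{1/3})$ as the best known upper bound for both. They prove the lower bound $\exp(\Omega(\log n/\log\log n))$, which they report was found independently for hashing by Zamir. Whether the truth is $n^{o(1)}$ is open [3, 12].

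### New results

We show that $1/3$ is not the right exponent for uniform dilations.

**Theorem 1.** For every $\varepsilon>0$ and every set $X$ of $n$ integers,
$$\int_0^1\Lambda_X(\alpha)\,d\alpha\ll_\varepsilon n^{2/7+\varepsilon}.$$
In particular $\min_\alpha\Lambda_X(\alpha)\ll_\varepsilon n^{2/7+\varepsilon}$.

There is no restriction on the size of the elements of $X$.

For the modular problem, suppose the elements of $X$ are distinct modulo a prime $p>n$, and put
$$M_p(X)=\frac1{p-1}\sum_{\theta=1}^{p-1}\Lambda_X(\theta/p).$$
If $a\ne0$ and $\theta=a/n\in\mathbb F_p$, then multiplication by $\theta$ maps each bin of $f_{a,b}$ into a translate of $\{0,\dots,\lfloor p/n\rfloor\}$. The case $a=0$ has probability $1/p$. Hence
$$\mathbb E[\text{maximum load of }f_{a,b}\text{ on }X]\le M_p(X)+1. \tag{1}$$

**Theorem 2.** Let $p>n$ be prime, let $X$ consist of $n$ integers that are distinct modulo $p$, and let $\varepsilon>0$.

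* **(a)** If $r\ge4$ is an integer and $p\ge n^{2+2r/7}$, then $M_p(X)\ll_{r,\varepsilon}n^{2/7+1/(7r)+\varepsilon}$.
* **(b)** If $0<\gamma\le1/7$ and $p\ge n^{3+\gamma}$, then $M_p(X)\ll_\varepsilon n^{1/3-\gamma/12+\varepsilon}$.
* **(c)** For every $p$, we have $M_p(X)\ll_\varepsilon p^{1/5}n^\varepsilon$.

For example, when $p\ge n^6$, as in the standing assumptions of [12], part (a) gives the exponent $29/98<0.296$. Part (c) improves Knudsen's bound when $p\le n^{5/3-\gamma}$.

**Corollary 3.** Let $X\subset\{0,\dots,u-1\}$ have $n$ elements. The expected maximum load is $O_\varepsilon(n^{2/7+\varepsilon})$, uniformly in $u$ and $X$, for each of the following hash functions.

1. $f_{a,b}$, with any fixed prime $p\ge nu$.
2. $f_{a,b}$, with $p$ a uniformly random prime in $(u,2u]$.
3. $x\mapsto\lfloor n((ax+b)\bmod q)/q\rfloor$, with any integer $q\ge nu$ and $a,b$ uniform modulo $q$. When $n$ and $q$ are powers of two, this is Dietzfelbinger's multiply-add-shift scheme [6].

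We do not reach $n^{o(1)}$. We also do not improve Knudsen's bound for worst-case subsets of $\mathbb F_p$ when the prime is fixed and lies between $n^{5/3}$ and $n^3$.

### Method and credit

For a fixed multiplier $\theta$, the bins are parallel arithmetic progressions, or "lines", in $\mathbb F_p$. The loads form an x-ray transform of $1_X$, and $M_p(X)$ is its $L^1(L^\infty)$ norm.

Oberlin [11] bounded the Euclidean x-ray transform by the arithmetic method of Katz and Tao [7]. One counts pairs of lines meeting in a slice and sorts them by a linear form determined by two other slices. Oberlin's observation is that the fibres can be bounded by counting parallel lines, so that no separation of directions is needed. Lemma 6 below is a three-slice count that resembles this one. It is adapted from the midpoint count of Chen and Korsky [5, Lemma 2.1] for unions of complete progressions. It says that a set with heavy bins has few solutions to each fixed three-term linear equation with coefficients summing to zero.

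The difficulty is that a heavy bin may be a very sparse subset of its progression, and need not satisfy any equation with small coefficients. In outline, we proceed as follows. Suppose the load is typically $L$, and ignore factors $n^{o(1)}$. A variant of Knudsen's division by primes [8] shows that a random dilate has about $L^2$ points lying in clusters of relative diameter $1/(nL)$. We classify these clusters by the heights of the ratios of their differences, using a threshold $h$. For large $p$, the numbers of points contributed are:

* at most $nh/L^2$ from heights up to $h$, by the slice count;
* at most $n/(Lh)$ from heights between $h$ and $nL$, by an entropy argument (Lemma 5);
* at most $n/L^2$ from larger heights, by a lattice count.

Taking $h=\sqrt L$ gives $L^{7/2}\le n$.

The use of graphs of ratios of small height goes back to [1, 9]. Passing to a "spread" subset is a device familiar from [2]. The proofs below use only the divisor bound $\tau(N)\ll_\varepsilon N^\varepsilon$, the prime number theorem, and basic properties of Shannon entropy $\mathbb H$.

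**Notation.** For $z\in\mathbb F_p$, let $\langle z\rangle$ be its integer representative in $(-p/2,p/2)$. The *height* of a nonzero reduced fraction $a/b$ is $\max(|a|,|b|)$.

## 2. Two lemmas on fractions modulo $p$

**Lemma 4.** Let $w,w'\in\mathbb F_p^*$ and $Y>0$. The set
$$\{(t,t')\in\mathbb Z^2:\ |t|,|t'|\le Y,\ \ t'w=tw'\text{ in }\mathbb F_p\}$$
either lies on a line through the origin or has at most $24Y^2/p$ elements.

*Proof.* The set contains the origin and lies in a lattice of determinant $p$. Suppose it has $N$ points and is not collinear, so $N\ge3$. A triangulation of its convex hull using all $N$ points has at least $N-2$ triangles, each of area at least $p/2$. Thus $N\le3(N-2)\le24Y^2/p$. ∎

Call a finite nonempty set $J$ of nonzero integers *$\sigma$-spread* if
$$|J\cap d\mathbb Z|\le d^{-\sigma}|J|\qquad\text{for every integer }d\ge1.$$
For $W\subset\mathbb F_p^*$, let $V_\sigma(W,\Delta)$ be the set of $v\in\mathbb F_p^*$ for which there is a $\sigma$-spread set $J\subset[-\Delta,\Delta]$ with $Jv\subset W$.

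The trivial bound for its size is $2\Delta|W|$. The next lemma almost removes the factor $\Delta$ when $p$ is large.

**Lemma 5.** Let $\sigma,\varepsilon>0$ and let $k\ge1$ be an integer. If $|W|\le n$ and $1\le\Delta\le n^2$, then
$$|V_\sigma(W,\Delta)|\ll_{\sigma,k,\varepsilon}n^{1+\varepsilon}\left(n^{1/k}+\Delta^2(n/p)^{1/k}\right).$$

*Proof.* Write $V=V_\sigma(W,\Delta)$ and assume $V\neq\emptyset$. Fix a witnessing set $J_v$ for each $v\in V$. No element of $J_v$ is divisible by $p$, because $0\notin W$. Put $\tau_0=\max_{1\le N\le\Delta^k}\tau(N)$.

*A random walk.* Choose $v$ uniformly in $V$ and then $j$ uniformly in $J_v$, and set $w=jv\in W$. Since $j$ and $w$ determine $v$,
$$\mathbb H(j\mid w)\ge\mathbb H(v\mid w)\ge\log(|V|/n). \tag{2}$$

Let $w_0$ have the law of $w$. For $i=1,\dots,k$, let $\mathcal F_{i-1}$ denote all choices made so far, and do the following.

* Choose $(v_i,b_i)$ with the law of $(v,j)$ conditioned on $w=w_{i-1}$.
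* Choose $a_i$ uniformly in $J_{v_i}$, and set $w_i=a_iv_i$.

By induction, every $v_i$ is uniform in $V$ and every $w_i$ has the law of $w$. Also $b_iw_i=a_iw_{i-1}$.

Write the rational number $\rho_i=\prod_{l\le i}a_l/b_l$ in lowest terms as $N_i/D_i$, with $D_i>0$ and $N_0=D_0=1$. Define
$$c_i=\frac{|b_i|}{\gcd(b_i,N_{i-1})},\qquad g_i=\gcd(a_i,D_{i-1}c_i).$$
The reduced denominator of $\rho_{i-1}/b_i$ is $D_{i-1}c_i$, so $D_i=D_{i-1}c_i/g_i$. Therefore
$$c_1\cdots c_k=D_k\,g_1\cdots g_k. \tag{3}$$
We estimate $\mathbb H(c_1,\dots,c_k\mid w_0)$ in two ways.

*Lower bound.* Given $\mathcal F_{i-1}$ and $c_i$, there are at most $2\tau_0$ possibilities for $b_i$, since $b_i/c_i$ divides $N_{i-1}$. Moreover $\mathbb H(b_i\mid\mathcal F_{i-1})=\mathbb H(j\mid w)$. By (2) and the chain rule,
$$\mathbb H(c_1,\dots,c_k\mid w_0)\ge\sum_{i=1}^k\mathbb H(c_i\mid\mathcal F_{i-1})\ge k\log\frac{|V|}{2\tau_0n}. \tag{4}$$

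*Upper bound.* The integer $D_{i-1}c_i\le\Delta^k$ is determined before $a_i$ is chosen. Since $J_{v_i}$ is spread,
$$\mathbb E[g_i^\sigma\mid\mathcal F_{i-1},v_i,b_i]\le\sum_{d\mid D_{i-1}c_i}d^\sigma\,\frac{|J_{v_i}\cap d\mathbb Z|}{|J_{v_i}|}\le\tau_0 .$$
Jensen's inequality gives $\mathbb E\log g_i\le\sigma^{-1}\log\tau_0$. Gibbs' inequality, applied against the distribution $d^{-2}/\zeta(2)$ on the positive integers, then gives
$$\mathbb H(g_i)\le2\,\mathbb E\log g_i+\log\zeta(2)\le2\sigma^{-1}\log\tau_0+1.$$

Next, $N_kw_0=D_kw_k$ in $\mathbb F_p$, and $|N_k|,D_k\le\Delta^k$. By Lemma 4, each pair $(w_0,w_k)$ allows at most $1+24\Delta^{2k}/p$ values of $\rho_k$. There are at most $n$ values of $w_k$.

Finally, by (3), the values $\rho_k,g_1,\dots,g_k$ determine the integer $c_1\cdots c_k\le\Delta^k$. They therefore leave at most $\tau_0^k$ possibilities for $(c_1,\dots,c_k)$. Altogether,
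$$\mathbb H(c_1,\dots,c_k\mid w_0)\le\log\!\left(n+\frac{24n\Delta^{2k}}p\right)+k\left(1+(1+2/\sigma)\log\tau_0\right).$$
Comparison with (4) yields
$$|V|\le2e\,\tau_0^{\,2+2/\sigma}\,n\left(n+24n\Delta^{2k}/p\right)^{1/k}.$$
Since $\Delta^k\le n^{2k}$, the divisor bound finishes the proof. ∎

## 3. Heavy lines and the slice count

Sections 3–6 prove Theorem 2. Fix $0<\varepsilon<1/100$ and an integer $r\ge4$, taking $r=4$ for parts (b) and (c). Since $M_p(X)\le n$, we may assume that $n$ is large in terms of $\varepsilon$ and $r$.

Write $F\lesssim G$ if $F\le Cn^{c\varepsilon}G$, where $c$ is absolute and $C$ depends only on $\varepsilon$ and $r$. As $\varepsilon$ is arbitrary, it suffices to prove the bounds in this notation. We regard $X$ as a subset of $\mathbb F_p$. From now on, probabilities refer to a uniform $\theta\in\mathbb F_p^*$.

Every positive integer is at most the sum of the powers of two not exceeding it. So there is a power of two $L\le n$ such that, with
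$$\delta=\mathbb P(\Lambda_X(\theta/p)\ge L),\qquad A=\delta L,$$
we have $M_p(X)\le(1+\log_2n)A$. It is enough to bound $A$. We may assume $A\ge n^{1/5}$, since otherwise all three assertions hold. Then $L\ge n^{1/5}$ and $\delta\ge n^{-4/5}$.

Put $K=\lfloor p/n\rfloor$. When $\Lambda_X(\theta/p)\ge L$, choose a set $B_\theta\subset X$ of exactly $L$ points and an element $c_\theta\in\mathbb F_p$ such that
$$\theta x=c_\theta+t_\theta(x),\qquad t_\theta(x)\in\{0,\dots,K\}\qquad(x\in B_\theta).$$
Otherwise put $B_\theta=\emptyset$. Define the set of popular points
$$X'=\{x\in X:\ \mathbb P(x\in B_\theta)\ge A/(2n)\}.$$
Since $\mathbb E|B_\theta|=A$, we have $\mathbb E|B_\theta\cap X'|\ge\delta L/2$. The $\theta$ with $|B_\theta\cap X'|<L/4$ contribute at most $\delta L/4$ to this expectation. Hence
$$\mathbb P(|B_\theta\cap X'|\ge L/4)\ge\delta/4. \tag{5}$$

**Lemma 6 (three slices).** For every $\lambda\in\mathbb F_p\setminus\{0,1\}$, the set
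$$G_\lambda=\{(x,y,z)\in X'\times X\times X:\ z-x=\lambda(y-x)\}$$
has at most $12n^2/A$ elements.

*Proof.* Let $N(\theta)$ count the triples in $G_\lambda$ with $x\in B_\theta$. By the definition of $X'$,
$$\mathbb E N(\theta)\ge|G_\lambda|\,A/(2n).$$

A triple is determined by $(y,z)$, because $x=(z-\lambda y)/(1-\lambda)$. Put
$$Y=\frac{\theta\lambda}{1-\lambda}X,\qquad Z=\frac\theta{1-\lambda}X,\qquad I=\{0,\dots,K\}.$$
If $B_\theta\ne\emptyset$, then $N(\theta)$ is at most the number of pairs $(y',z')\in Y\times Z$ with $z'-y'\in c_\theta+I$.

Set $c'=c_\theta+\lfloor K/2\rfloor$. For each such pair, $z'+I$ and $y'+c'+I$ share at least $|I|/2$ elements. Let $P(Y)$ be the number of pairs $(y_1,y_2)\in Y^2$ with $|\langle y_1-y_2\rangle|\le K$, and define $P(Z)$ likewise. By Cauchy–Schwarz,
$$\frac{|I|}2N(\theta)\le\|1_Z*1_I\|_2\,\|1_{Y+c'}*1_I\|_2\le|I|\sqrt{P(Y)P(Z)}.$$
So $N(\theta)\le P(Y)+P(Z)$ for every $\theta$.

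Each of $Y$ and $Z$ is a uniformly random nonzero dilate of $X$. Hence
$$\mathbb E P(Y)=\mathbb E P(Z)\le n+n(n-1)\frac{2K}{p-1}\le3n.$$
Thus $|G_\lambda|A/(2n)\le6n$. ∎

## 4. Heavy lines produce many clusters

Set
$$Q=\lceil n^{3\varepsilon}\rceil,\qquad S=\frac L{16Q},\qquad m=nS,\qquad R=\frac pm .$$
Then $S$ tends to infinity with $n$, and
$$S\gtrsim L\ge A,\qquad S\le n/16,\qquad m\le n^2/16. \tag{6}$$
For $x\in X$, put $W_x=(X-x)\setminus\{0\}$ and
$$T(\theta,x)=\{\langle\theta w\rangle:\ w\in W_x\}\cap[-R,R].$$
Call $x$ *rich for $\theta$* if $x\in X'$ and $|T(\theta,x)|\ge Q$. Let $\mathcal R$ be the expected number of rich points.

We first discard a few multipliers. For a nonzero integer $t$, let $\tau_*(t)$ count its positive divisors not exceeding $n^2$. Call $\theta$ *good* if
$$\tau_*(\langle\theta(x-y)\rangle)\le n^\varepsilon\qquad\text{for all distinct }x,y\in X.$$

**Lemma 7.** The probability that $\theta$ is not good is at most $n^{-2}$.

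*Proof.* For $x\ne y$, the integer $t=|\langle\theta(x-y)\rangle|$ is uniform in $\{1,\dots,(p-1)/2\}$. It is therefore divisible by a given $N$ with probability at most $1/N$. With $j=\lceil6/\varepsilon\rceil$, the divisor bound gives
$$\mathbb E\,\tau_*(t)^j\le\sum_{d_1,\dots,d_j\le n^2}\frac1{\operatorname{lcm}(d_1,\dots,d_j)}\le\sum_{N\le n^{2j}}\frac{\tau(N)^j}N\ll_j n.$$
Markov's inequality and a union bound over $x,y$ give probability $O_\varepsilon(n^{-3})$. ∎

**Lemma 8.** $\mathcal R\gtrsim A^2$.

*Proof.* Let $\mathcal P$ be the set of primes in $(S,2S]$. Then $S\lesssim|\mathcal P|\le2S$, and all these primes are smaller than $p$. Call $\theta$ *useful* if it is good and $|B_\theta\cap X'|\ge L/4$. By (5) and Lemma 7, this has probability at least $\delta/8$.

*Clusters from one line.* Let $\theta$ be useful and let $s\in\mathcal P$. Partition $B_\theta\cap X'$ according to $t_\theta(x)\bmod s$. Call a class large if it has more than $Q$ elements, and let $\nu_s$ be the number of large classes.

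The other classes contain at most $2SQ=L/8$ points, so the large classes contain at least $L/8$ points. By Cauchy–Schwarz, at least $L^2/(128\nu_s)$ ordered pairs of distinct points lie in a common class.

For $x,y\in B_\theta$ we have $t_\theta(x)-t_\theta(y)=\langle\theta(x-y)\rangle$. Since $\theta$ is good, a pair of distinct points lies in a common class for at most $n^\varepsilon$ primes $s$. Thus $\sum_s1/\nu_s\le128n^\varepsilon$, and Cauchy–Schwarz gives
$$\sum_{s\in\mathcal P}\nu_s\ge\frac{|\mathcal P|^2}{128n^\varepsilon}\gtrsim S^2. \tag{7}$$

Let $U(\theta,s)$ consist of one point from each large class. Put $U(\theta,s)=\emptyset$ if $\theta$ is not useful.

Every $x\in U(\theta,s)$ is rich for $\theta/s$. Indeed, there are at least $Q$ other points $y$ in its class. For each of them, $(\theta/s)(y-x)$ is represented by the integer $(t_\theta(y)-t_\theta(x))/s$, whose absolute value is at most $K/S\le R$.

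*Different primes give nearly disjoint sets.* Fix $\phi\in\mathbb F_p^*$ and write $U_s=U(\phi s,s)$. All points of $\bigcup_sU_s$ are rich for $\phi$. We claim that $|U_s\cap U_{s'}|\le1$ for $s\ne s'$.

Suppose distinct points $x,y$ lie in both sets. Put $t=\langle\phi s(x-y)\rangle$ and $t'=\langle\phi s'(x-y)\rangle$. Then $|t|,|t'|\le K$ and $s't\equiv st'\pmod p$. Since $|s't-st'|\le4SK<p$, we get $s't=st'$, so $s\mid t$. This is impossible, because $x$ and $y$ represent different classes modulo $s$. The claim follows.

Since $|U_s|\le2S$, Cauchy–Schwarz now gives
$$\Big(\sum_s|U_s|\Big)^2\le\Big|\bigcup_sU_s\Big|\sum_{s,s'}|U_s\cap U_{s'}|\le8S^2\,\Big|\bigcup_sU_s\Big|.$$
If $\phi$ is uniform in $\mathbb F_p^*$, so is each $\phi s$. Hence (7) gives $\mathbb E_\phi\sum_s|U_s|\gtrsim\delta S^2$. By Jensen's inequality, $\mathcal R\gtrsim\delta^2S^2\gtrsim A^2$. ∎

## 5. There cannot be many clusters

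**Lemma 9.** For every $h\ge1$,
$$\mathcal R\lesssim\frac{n^2h}{Am}+\frac{n^3}{m^2}+\frac{n^2}m\,\Phi(h),$$
where
$$\Phi(h)=\max_\Delta\ \min_{1\le k\le r}\left(\frac{n^{1/k}}\Delta+\Delta\,(n/p)^{1/k}\right).$$
Here $k$ is an integer, and $\Delta$ runs over the powers of two with $h<\Delta<2\min(m,R)$. An empty maximum is zero.

*Proof.* Multipliers that are not good contribute at most $1/n\le n^3/m^2$ to $\mathcal R$. Consider pairs $(\theta,x)$ with $\theta$ good and $x$ rich for $\theta$, and write $T=T(\theta,x)$. Every such pair has at least one of the following three types.

**Type I: some distinct $t,t'\in T$ have a ratio of height at most $h$.**

Write $t'/t=a/b$ in lowest terms, with $b>0$ and height $H\le h$. Then $t=bg$ and $t'=ag$ for an integer $g$ with $0<|g|\le R/H$.

Let $y,z\in X$ satisfy $t=\langle\theta(y-x)\rangle$ and $t'=\langle\theta(z-x)\rangle$. The points $x,y,z$ are distinct. So $a/b$ reduces to an element $\lambda\in\mathbb F_p\setminus\{0,1\}$, and $(x,y,z)\in G_\lambda$. The fraction $a/b$, this triple and $g$ together determine $\theta=bg/(y-x)$.

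There are at most $4H$ fractions of height $H$. By Lemma 6, the contribution to $\mathcal R$ is at most
$$\frac1{p-1}\sum_{1\le H\le h}4H\cdot\frac{12n^2}A\cdot\frac{2R}H\ll\frac{n^2h}{Am}. \tag{8}$$
This estimate does not use that $\theta$ is good.

**Type II: some $t,t'\in T$ have a ratio of height greater than $m$.**

Fix $x$ and $w,w'\in W_x$. We count the $\theta$ for which $(t,t')=(\langle\theta w\rangle,\langle\theta w'\rangle)$ is such a pair. Different $\theta$ give different nonzero points of the set in Lemma 4, with $Y=R$.

If that set is not collinear, it has at most $24R^2/p=24R/m$ points. If it is collinear and some such $\theta$ exists, all its points are integer multiples of a primitive vector of sup norm greater than $m$. It then has at most $2R/m$ nonzero points.

Summing over $x,w,w'$, the contribution is at most
$$\frac{n^3}{p-1}\cdot\frac{24R}m\ll\frac{n^3}{m^2}.$$

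**Type III: every ratio of distinct elements of $T$ has height in $(h,m]$.**

Fix $t_0\in T$. For each $t\in T$, the reduced denominator of $t/t_0$ divides $t_0$ and is at most $m\le n^2$. As $\theta$ is good, at most $n^\varepsilon$ denominators occur. So one denominator $b$ occurs at least $Qn^{-\varepsilon}\ge n^{2\varepsilon}$ times. With $g=t_0/b\in\mathbb Z$, the corresponding numerators form a set
$$J_0\subset[-m,m]\setminus\{0\},\qquad|J_0|\ge n^{2\varepsilon},\qquad gJ_0\subset T.$$

Put $\sigma=\varepsilon/2$. Choose an integer $d\ge1$ maximizing $d^\sigma|J_0\cap d\mathbb Z|$, and let $J=(J_0\cap d\mathbb Z)/d$. Comparing $d$ with its multiples shows that $J$ is $\sigma$-spread. Comparing $d$ with $1$, and using $d\le m\le n^2$, gives
$$|J|\ge d^{-\sigma}|J_0|\ge n^\varepsilon\ge2.$$

Let $j_*=\max_{j\in J}|j|$. Since $gdJ\subset T$, two distinct elements of $J$ have a ratio of height greater than $h$. Thus
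$$h<j_*\le\min(m,R),\qquad0<|gd|\le R/j_*.$$
Let $\Delta$ be the power of two with $j_*\le\Delta<2j_*$, and let $v=gd/\theta\in\mathbb F_p^*$. Then $Jv\subset W_x$, so $v\in V_\sigma(W_x,\Delta)$. Moreover $\theta v$ is represented by a nonzero integer of absolute value at most $2R/\Delta$.

For given $x$, $\Delta$ and $v$, there are therefore at most $4R/\Delta$ choices of $\theta$. The contribution is at most
$$\frac1{p-1}\sum_{x\in X}\sum_\Delta\frac{4R}\Delta\,|V_\sigma(W_x,\Delta)|.$$
There are $O(\log n)$ values of $\Delta$, all at most $n^2$. Apply Lemma 5 with the best $k\le r$ for each $\Delta$. This bounds the contribution by $\lesssim(n^2/m)\Phi(h)$. ∎

## 6. Proof of Theorem 2

By (6) we have $m\gtrsim nA$. Lemmas 8 and 9 therefore give, for every $h\ge1$,
$$A^2\lesssim\frac{nh}{A^2}+\frac nA\,\Phi(h). \tag{9}$$

Suppose that a number $\ell<1/3$, with $\eta=1-3\ell$, satisfies
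$$7\ell-2\ge\frac1r\qquad\text{and}\qquad p\ge n^{F(k)}\quad(2\le k\le r), \tag{10}$$
where
$$F(k)=2+\frac1{k-1}+2k\eta.$$
We claim that $A\lesssim n^\ell$.

Take $h=n^{4\ell-1}$. The first condition in (10) says that $h\ge n^{1/r+\eta}$. Consider any $\Delta$ in the definition of $\Phi(h)$.

* If $\Delta\ge n^{1+\eta}$, take $k=1$. Since $\Delta<2R$,
$$\frac n\Delta+\frac{\Delta n}p\le n^{-\eta}+\frac2S.$$

* Otherwise there is an integer $2\le k\le r$ with $n^{1/k+\eta}\le\Delta<n^{1/(k-1)+\eta}$. By (10), $(n/p)^{1/k}\le n^{-1/(k-1)-2\eta}$. Hence
$$\frac{n^{1/k}}\Delta+\Delta(n/p)^{1/k}\le2n^{-\eta}.$$

Thus $\Phi(h)\lesssim n^{-\eta}+1/A$. Since $4\ell>1$, inequality (9) becomes
$$A^2\lesssim\frac{n^{4\ell}}{A^2}+\frac{n^{3\ell}}A.$$
Whichever term is larger, $A\lesssim n^\ell$, as claimed.

**(a)** Take $\ell=\frac27+\frac1{7r}$, so that $7\ell-2=1/r$ and $\eta=\frac{r-3}{7r}$. The function $F$ is convex, so it suffices to check that $F(2)$ and $F(r)$ are at most $2+2r/7$. The inequality
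$$F(2)=3+\frac{4(r-3)}{7r}\le2+\frac{2r}7$$
is equivalent to $(2r-3)(r-4)\ge0$. Also
$$F(r)=2+\frac{2r}7+\frac1{r-1}-\frac67<2+\frac{2r}7.$$
So (10) holds.

**(b)** Take $r=4$ and $\ell=\frac13-\frac\gamma{12}\ge\frac9{28}$, so that $7\ell-2\ge1/4$ and $\eta=\gamma/4$. Then $F(2)=3+\gamma$ and $F(4)=\frac73+2\gamma<3$. By convexity, (10) holds.

**(c)** Rich points exist by Lemma 8, so $R\ge1$. With $h=R$, every pair $(\theta,x)$ with $x$ rich for $\theta$ satisfies the Type I condition. Lemma 8 and (8) give
$$A^2\lesssim\frac{n^2R}{Am}=\frac{n^2p}{Am^2}\lesssim\frac p{A^3}.$$
Hence $A\lesssim p^{1/5}$. ∎

## 7. Proofs of Theorem 1 and Corollary 3

Suppose $X$ has diameter at most $u$ and $|\alpha-\beta|\le1/(nu)$. Then the numbers $(\beta-\alpha)x$, for $x\in X$, lie in an interval of length $1/n$. Points whose $\alpha$-multiples lie in an arc of length $1/n$ therefore have their $\beta$-multiples in an arc of length $2/n$. It follows that
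$$\Lambda_X(\alpha)\le2\Lambda_X(\beta). \tag{11}$$
Write $\mathcal I=\int_0^1\Lambda_X(\alpha)\,d\alpha$. For every integer $q\ge nu$, (11) gives
$$\frac12\,\mathcal I\le\frac1q\sum_{a=0}^{q-1}\Lambda_X(a/q)\le2\,\mathcal I. \tag{12}$$

*Proof of Theorem 1.* Let $u$ be the diameter of $X$. Choose $r\ge4$ with $1/(7r)\le\varepsilon/2$, and choose a prime $p>\max(nu,n^{2+2r/7})$. The elements of $X$ are distinct modulo $p$. By (12) and Theorem 2(a),
$$\mathcal I\le2M_p(X)+2\ll_\varepsilon n^{2/7+\varepsilon}.\qquad∎$$

*Proof of Corollary 3.* Part 1 follows from (1), (12) and Theorem 1. In part 3 the maximum load is at most $\Lambda_X(a/q)$, so (12) and Theorem 1 apply again.

For part 2, choose $r$ as in the proof of Theorem 1. If $u\ge n^{2+2r/7}$, then Theorem 2(a) applies to every prime in $(u,2u]$, and we are done by (1).

Otherwise $\log u\ll_\varepsilon\log n$. The fractions $\theta/p$, with $p\in(u,2u]$ prime and $1\le\theta<p$, are pairwise at distance at least $1/(4u^2)$. Since $u\ge n$, we may apply (11) on the disjoint intervals $[\theta/p,\ \theta/p+1/(4u^2))$. This gives
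$$\sum_{u<p\le2u}\ \sum_{\theta=1}^{p-1}\Lambda_X(\theta/p)\le8u^2\,\mathcal I.$$
There are $\gg u/\log u$ such primes, and each has $p-1\ge u$. So the average of $M_p(X)$ over them is $O(\mathcal I\log u)$. Theorem 1, applied with $\varepsilon/2$, and (1) complete the proof. ∎
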